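# Dimension bounds and a structure theorem for the algebra of multiple divisor sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the algebra of generating functions of multiple divisor sums is, over ℂ, the tensor product of the ring of modular forms and the coordinate ring of an explicit pro-unipotent group. In particular it is a free polynomial algebra. We deduce exponential lower bounds and nearly sharp upper bounds for its dimensions. The upper bounds equal the values conjectured by Bachmann and Kühn through weight 31, and those conjectured by Okounkov through weight 35.

## 1. Introduction

For $k_i\ge1$ and $d_i\ge 0$, the *bi-bracket*
$$\sum_{m_1>\dots>m_r>0}\ \sum_{n_1,\dots,n_r>0}\ \prod_i \frac{m_i^{d_i}\,n_i^{k_i-1}}{d_i!\,(k_i-1)!}\,q^{m_in_i}$$
has weight $\sum(k_i+d_i)$. The *brackets* $[k_1,\dots,k_r]$ are the case $d_i=0$. Let $\mathcal Z$, $\mathcal{MD}$ and $\mathcal Z^\sharp$ be the ℚ-spans of 1 together with, respectively, all bi-brackets, all brackets, and the brackets with all $k_i\ge2$. They are algebras filtered by weight [BK1, Ba].

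Write $\preceq$ for coefficientwise inequality, and put
$$\mathsf M=\frac1{(1-x^4)(1-x^6)},\qquad \mathsf S=x^{12}\mathsf M,\qquad \mathsf O=\frac{x^3}{1-x^2},$$
$$Q=1-x-x^2-x^3+x^6+x^7+x^8+x^9,$$
$$Q^\sharp=1-x^2-x^3-x^4-x^5+x^8+x^9+x^{10}+x^{11}+x^{12}.$$
Let $h$ and $h^\sharp$ be the Hilbert series of $\operatorname{gr}\mathcal Z$ and $\operatorname{gr}\mathcal Z^\sharp$.

### Previous results

- Bachmann and Kühn [BK1] proved that $\mathcal{MD}$ is a filtered differential algebra, and a polynomial ring in $[1]$ over the admissible brackets. They determined $\dim \mathrm{Fil}_k\mathcal{MD}$ for $k\le5$ and computed lower bounds for $k\le11$.
- Hirose, Maesaka and Watanabe [HMW] proved $\mathcal{MD}=\mathcal Z$. Their formulas do not raise the weight, so the two filtrations agree.
- Okounkov [Ok] conjectured $h^\sharp=1/Q^\sharp$. Bachmann and Kühn [BK2] conjectured $h=1/Q$, proved this for $k\le7$, and computed matching lower bounds in further weights. They also conjectured that $\mathcal Z$ is a polynomial algebra over the quasimodular forms.
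- Bachmann and Kanno [BKa] proved that multiple Eisenstein series are graded by weight. By their Fourier expansions, their Hilbert series is then $h^\sharp$. Using a transformation law of Yu [Yu], Kina [Ki] proved a bound equivalent to
$$h^\sharp\preceq(\mathsf M-\mathsf S)/(1-x^2-\mathsf O).$$
It exceeds Okounkov's value in weight 12 and has growth rate $1.490\ldots$

I know of no earlier upper bound for $\mathcal Z$ with growth rate below 2, and of no exponential lower bound for either algebra.

### New results

**Theorem A.** We have
$$\frac{\mathsf M}{1-x-x^2}\ \preceq\ h\ \preceq\ \frac1{Q-x^{32}-x^{36}+x^{37}+x^{38}+x^{44}},$$
$$\frac{\mathsf M}{1-x^2-x^2\mathsf O}\ \preceq\ h^\sharp\ \preceq\ \frac1{Q^\sharp-x^{36}+x^{38}}.$$

So the conjectured dimensions are upper bounds for $k\le31$ and $k\le35$ respectively. The growth rate of $\mathcal Z$ lies between $1.618\ldots$ and $1.766\ldots$, and the upper value is within $10^{-7}$ of the conjectured rate. For $\mathcal Z^\sharp$ the two values are $1.362\ldots$ and $1.479\ldots$

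Let $\mathcal M=\mathbb C[E_4,E_6]$.

**Theorem B.** There is an explicit graded Lie algebra $\mathfrak u$, generated by elements $\sigma,\delta,s_3,s_5,\dots$ of weights $1,2,3,5,\dots$, and a quotient $\mathfrak u^\sharp$ in which $\sigma=0$, with the following property. If $U,U^\sharp$ are the associated pro-unipotent groups, then as filtered algebras
$$\mathcal Z\otimes\mathbb C\cong\mathcal M\otimes\mathcal O(U),\qquad \mathcal Z^\sharp\otimes\mathbb C\cong\mathcal M\otimes\mathcal O(U^\sharp).$$
Moreover, $\mathcal{MD}=\mathcal Z$ and $\mathcal Z^\sharp$ are free polynomial algebras over the rational quasimodular forms.

**Corollary.** The lower bounds $51,92,165,294,523,928$ of [BK1] for $\dim\mathrm{Fil}_k\mathcal{MD}$, $6\le k\le11$, are exact. The recursion $d'_k=2d'_{k-2}+2d'_{k-3}$ proposed there fails at $k=12$. The conjecture $h=1/Q$ holds through weight 14.

Indeed, $\mathrm{Fil}_k\mathcal{MD}\subset\mathrm{Fil}_k\mathcal Z$, and Theorem A matches these numbers and the lower bounds $1644,2910,5147$ of [BK2] for $k=12,13,14$. The recursion would give $1645$ for $k=12$.

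The two dimension conjectures remain open in general. I prove neither the conjectured lower bounds nor the exact conjectured upper bounds beyond weights 31 and 35.

### Method and credit

We encode all bi-brackets in one automorphism of a free algebra. Its modular cocycle continues across the real axis by means of a noncommutative double sine function (compare [Ru, Ta]). A three-term equation of Lewis–Zagier type [LZ] then confines the cocycle to $U$. Triviality of its monodromy gives two relations in $\mathfrak u$ for each cusp form.

For multiple Eisenstein series, jumps at rational directions, limits towards a cusp and a cuspidal obstruction appear in [Yu, Ki]. The weight-two operator $\delta$ parallels the one in [BI, BKa].

## 2. The generating automorphism

Let $\mathcal A=\mathbb C\langle\langle\alpha,a_1,a_2,\dots\rangle\rangle$, with $\alpha$ of weight 1 and $a_k$ of weight $k$. Let $\mathcal G$ be the group of continuous automorphisms that fix $\alpha$ and change each $a_k$ by terms of higher weight.

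Write $g=\sum g^{(n)}$, where $g^{(n)}$ raises weight by $n$, and put $g_\omega=\sum\omega^{-n}g^{(n)}$. The *coefficients* of $g^{(n)}$ are its matrix entries in the basis of words. Let $T$ be the reversal of words, and put $\bar g=TgT$.

Holomorphy and estimates are meant coefficientwise. Constants and exponents $p$ may depend on the coefficient. Estimates in vertical strips are uniform on closed substrips.

Put
$$L(z)=1+\sum_k a_kz^{-k},\qquad e_k(z)=\frac{(-2\pi i)^k}{(k-1)!}\sum_{n>0}n^{k-1}e^{2\pi inz}.$$
Then $e_1=\pi\cot\pi z+\pi i$, and $e_k=\sum_{n\in\mathbb Z}(z+n)^{-k}$ for $k\ge2$. Let
$$E_\omega(z)=1+\sum_k a_k\omega^{-k}e_k(z/\omega),\qquad E=E_1.$$

Give $z^jw$ the *degree* $j+\operatorname{wt}w$. A meromorphic germ $f$ at 0 whose weight-zero part is 1 factors uniquely as $f=[f]\,f_+$. Here $[f]-1$ has only negative powers of $z$, and $f_+$ is holomorphic. This follows by induction on the weight.

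Let $(\omega,\omega')$ be a basis of a lattice $\Lambda$ with $\operatorname{Im}(\omega'/\omega)>0$. Let $\eta$ be the Weierstrass quasi-period map. Define
$$\Pi(z)=\prod_{m\ge0}e^{-m\alpha/\omega}E_\omega(z+m\omega')e^{m\alpha/\omega},$$
with larger $m$ to the left, and define $\Theta=\Theta(\omega,\omega')$ by $\Theta(\alpha)=\alpha$ and
$$\Theta(L)=[f],\qquad f=\exp\Big(-\frac{\eta(\omega)z\alpha}{2\pi i\,\omega}\Big)\Pi(z).$$

The series $f$ is $L$ plus terms of positive degree, so $\Theta\in\mathcal G$. Also $\Theta(t\omega,t\omega')=\Theta(\omega,\omega')_t$. Since $\Theta$ depends only on $\omega$ and $\Lambda$, we often write $\Theta(\omega)$.

For the basis $(1,\tau)$, with $q=e^{2\pi i\tau}$, we have $\eta(1)=2G$, where $G=\zeta(2)+(2\pi i)^2[2]$. In this case write $\Pi=P\,E$, with $P$ the product over $m\ge1$.

Let $I$ be the closed ideal generated by $\alpha$ and $a_1$. For $g\in\mathcal G$, let $g^\sharp$ be the automorphism $a_k\mapsto g(a_k)\bmod I$ ($k\ge2$) of $\mathcal A/I$. If $g$ preserves $I$, then $(gg')^\sharp=g^\sharp g'^\sharp$.

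Put $\mathcal F_n=\mathrm{Fil}_n\mathcal Z\otimes\mathbb C\subset\mathbb C[[q]]$, and define $\mathcal F_n^\sharp$ similarly.

**Lemma 1.** The coefficients of $\Theta^{(j)}(1,\tau)$, $j\le n$, span $\mathcal F_n$. Those of $\Theta^{\sharp(j)}(1,\tau)$ span $\mathcal F_n^\sharp$.

*Proof.* The degree-$j$ coefficients of $f$ lie in $\mathcal F_j$. Since $\mathcal F_i\mathcal F_j\subset\mathcal F_{i+j}$, so do those of $[f]$.

Conversely, the elements $(\operatorname{ad}\alpha)^da_k$ generate a free algebra. So the weight-$n$ coefficients of $P(0)$ span the bi-brackets of weight $n$. Let $w$ be a word of weight $n$, and take $\ell>n$. Compare the coefficients of $z^{-\ell}wa_\ell$ in $f=[f]f_+$. The coefficient of a prefix of $w$ in $[f]$ has a pole of order at most $n$. Hence the coefficient of $wa_\ell$ in $\Theta(a_\ell)$ equals that of $w$ in $P(0)$.

The same argument works modulo $I$. ∎

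## 3. Continuation across the real axis

**Lemma 2.** Let $f$ be a scalar holomorphic function on $a<\operatorname{Re}z<b$. Suppose that $f\ll\varepsilon(1+|z|)^{-3/2}$ for $\operatorname{Im}z\ge0$, and $f\ll\varepsilon(1+|z|)^p$ for $\operatorname{Im}z\le0$.

Then $y(z+1)-y(z)=f(z)$ has exactly one holomorphic solution on $a<\operatorname{Re}z<b+1$ of polynomial growth with $y(i\infty)=0$. It satisfies $y\ll\varepsilon$ for $\operatorname{Im}z\ge0$, and $y\ll\varepsilon(1+|z|)^{p+1}$ for $\operatorname{Im}z\le 0$. If $f$ decays exponentially at $i\infty$, so does $y$.

*Proof.* For $a<c<b$ and $c<\operatorname{Re}z<c+1$, take
$$y(z)=\int_{c-i\infty}^{c+i\infty}\frac{f(t)\,dt}{e^{2\pi i(t-z)}-1}.$$
The residue theorem gives the equation. The kernel is bounded above $z$ and decays exponentially below $z$, which gives the estimates. A periodic entire function of polynomial growth is constant, which gives uniqueness. ∎

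We also use the following consequence of Liouville's theorem.

**(P)** Suppose a 1-periodic function has poles only on ℤ, has polynomial growth at $\pm i\infty$, tends to 1 at $i\infty$, and equals $L$ plus terms of positive degree at 0. Then it is $g(E)$ for a unique $g\in\mathcal G$.

For $\operatorname{Im}(\omega_2/\omega_1)>0$, set $W(\omega_1,\omega_2)=\Theta(\omega_1)\Theta(\omega_2)^{-1}$, in the lattice $\mathbb Z\omega_1+\mathbb Z\omega_2$.

**Proposition 3.** $W$ continues holomorphically to $\operatorname{Re}(\omega_1/\omega_2)>0$. There it satisfies $W(\omega_2,\omega_1)=\bar W(\omega_1,\omega_2)^{-1}$.

*Proof.* By homogeneity take $(\omega_1,\omega_2)=(N,1)$ with $\operatorname{Re}N>0$. Put $A(z)=e^{-z\alpha/N}E_N(z)e^{z\alpha/N}$. By Lemma 2 and induction on the weight, the problem
$$X(z+1)=A(z)X(z),\qquad X(i\infty)=1\tag{1}$$
has a unique holomorphic solution $X_+$ of polynomial growth on $0<\operatorname{Re}z<\operatorname{Re}N+1$. It is holomorphic in $N$, and it tends to 1 exponentially.

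The function $X_-(z)=e^\alpha X_+(z+N)e^{-\alpha}$ solves (1) on $-\operatorname{Re}N<\operatorname{Re}z<1$. Continue both solutions meromorphically by (1). The function
$$X_+^{-1}X_-=X_+(z+1)^{-1}A(z)X_-(z)$$
satisfies (P). So it equals $W'(E)$ for some $W'\in\mathcal G$, holomorphic in $N$.

*Identification with $W$.* Suppose also $\operatorname{Im}N<0$. Let $\Pi_1,\Pi_2$ belong to the bases $(N,1)$ and $(1,-N)$. Put
$$\tilde\Pi=e^{-z\alpha/N}\Pi_1e^{z\alpha/N}=\cdots A(z+1)A(z).$$
Then $R=\tilde\Pi X_-$ is 1-periodic and tends to 1 exponentially at $i\infty$. It satisfies
$$R(z)=e^{-\alpha}R(z-N)e^{\alpha}\,W'(E(z)).$$
Iterating gives $R=W'(\Pi_2)$. Thus $W'(\Pi_2)$ is $e^{-z\alpha/N}\Pi_1$ times a factor holomorphic at 0. Legendre's relation
$$\eta(\omega_1)/\omega_1-\eta(\omega_2)/\omega_2=2\pi i/(\omega_1\omega_2)\tag{2}$$
now gives $W'\Theta(1)=\Theta(N)$. So $W'=W$.

*Symmetry.* Put $B_\omega=e^{\alpha/2\omega}E_\omega e^{\alpha/2\omega}$, which is fixed by $T$. Let $\omega_1,\omega_2>0$. Rescaling $e^{(z-1/2)\alpha/N}X_+(z)e^{-\alpha/2}$ gives a function $Z$ on $0<\operatorname{Re}z<\omega_1+\omega_2$ with
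$$Z(z+\omega_2)=B_{\omega_1}(z)Z(z),\qquad Z(z+\omega_1)=Z(z)\,W(B_{\omega_2}(z)).$$
It is determined by the first equation, holomorphy, polynomial growth, and being exponentially close at $i\infty$ to
$$\exp\Big(\frac{z-(\omega_1+\omega_2)/2}{\omega_1\omega_2}\,\alpha\Big).$$
Applying $TW^{-1}$ to both equations shows that $TW^{-1}Z$ is the corresponding function for $(\omega_2,\omega_1)$. It also shows that $W(\omega_2,\omega_1)=TW^{-1}T$. Analytic continuation finishes the proof. ∎

We next describe the limit $N\to\infty$. Define
$$\Gamma_+(z)=\lim_n L(z)^{-1}\cdots L(z+n-1)^{-1}(n/i)^{a_1},$$
$$\Gamma_-(z)=\lim_n L(z-1)\cdots L(z-n)(in)^{a_1}.$$
We have $((z+1)/i)^{-a_1}L(z)(z/i)^{a_1}=1+O(|z|^{-2}\log^p|z|)$. Summing this error along horizontal rays shows the following.

- The limits exist, and are holomorphic for $\operatorname{Re}z>0$ and $\operatorname{Re}z<1$ respectively.
- Both solve $\Gamma(z+1)=L(z)\Gamma(z)$.
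- In vertical strips both are $O(\log^p|z|)$, and $(z/i)^{-a_1}\Gamma_\pm\to1$ at $i\infty$.

By (P), $\Gamma_+^{-1}\Gamma_-=\psi(E)$ for some $\psi\in\mathcal G$. This $\psi$ preserves $\mathcal A_0=\mathbb C\langle\langle a_1,a_2,\dots\rangle\rangle$.

Write $a_k(x)=e^{-x\alpha}a_ke^{x\alpha}$. Let $F$ solve $F'=e_1(x)a_1(x)F$ with $F(i\infty)=1$. At the regular singular point 0 we have
$$F(x)=H(x)(x/i)^{a_1}K,$$
where $H$ is holomorphic, $H(0)=1$, and $K\in\mathbb C\langle\langle\alpha,a_1\rangle\rangle$. (The element $K$ is a form of the Drinfeld associator.)

Define $\kappa\in\mathcal G$ and a derivation $\sigma$ by
$$\kappa(a_k)=K^{-1}a_kK,\qquad\sigma(a_k)=[a_1,a_k],\qquad\sigma(\alpha)=0.$$
Put $\Psi=\kappa\psi$. We will use this observation:

**(C)** An automorphism that fixes $\alpha$ and $a_1$ and preserves $\mathcal A_0$ commutes with $\kappa$, $\bar\kappa$ and $\sigma$.

Indeed, these act on $\mathcal A_0$ by conjugation or bracket with series in $\alpha,a_1$. In particular $\sigma$ commutes with $\kappa$ and $\bar\kappa$.

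Write $\approx$ for equality up to $O(|N|^{-1/3}\log^p|N|)$, as $\operatorname{Re}N\to+\infty$ with $\operatorname{Im}N$ bounded.

**Proposition 4.** $W(N,1)\approx N^\sigma\Psi$.

*Proof.* Consider (1) on $0<\operatorname{Re}z<1$ for the sign $+$, and on $-1<\operatorname{Re}z<0$ for the sign $-$. Put $x=z/N$ and
$$\tilde X=H(x)\Gamma_\pm(z)N^{-a_1}K.$$
For fixed $N$, $\tilde X\to1$ at $i\infty$.

The points $x$ lie in the region $|\operatorname{Re}x|\le\frac12+|\operatorname{Im}x|$. There $H$ is holomorphic, and it and its derivatives have polynomial growth. Towards the upper end, $H^{(j)}\ll|x|^{-j}\log^p|x|$.

Since $H'+Ha_1/x=e_1(x)a_1(x)H$, the defect $D=H(x+1/N)L(z)-A(z)H(x)$ equals
$$\begin{aligned}&\big(H(x+1/N)-H(x)-H'(x)/N\big)+\big(H(x+1/N)-H(x)\big)(L(z)-1)\\&\qquad+\sum_{k\ge2}N^{-k}\big(x^{-k}H(x)a_k-e_k(x)a_k(x)H(x)\big).\end{aligned}$$
Hence:

- $D\ll|Nz|^{-1}$ for $|x|\le2$;
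- $D\ll|z|^{-2}\log^p|z|$ for $|x|\ge2$ and $\operatorname{Im}z>0$;
- $D\ll|N|^{-2}|x|^p$ for $|x|\ge2$ and $\operatorname{Im}z<0$.

Now $Y=\tilde X^{-1}X_\pm$ satisfies $Y(z+1)-Y(z)=r(z)Y(z)$ and $Y(i\infty)=1$, where
$$r=-\tilde X(z+1)^{-1}D\,\Gamma_\pm N^{-a_1}K.$$
For $\operatorname{Im}z\ge0$,
$$r\ll\frac{\log^p(|N|+|z|)}{|z|(|N|+|z|)}\ll|N|^{-1/3}(1+|z|)^{-3/2}.$$
For $\operatorname{Im}z\le0$, $r\ll|N|^{-1/3}(1+|z|)^p$.

Lemma 2 and induction on the weight give $Y\approx1$ on compact subsets of $0<\operatorname{Re}z<1$. There, therefore,
$$W(E)=X_+^{-1}X_-\approx K^{-1}N^{a_1}\psi(E)N^{-a_1}K=\kappa N^\sigma\psi(E).$$
The $e_k$ are linearly independent, so the claim follows. ∎

## 4. The Lie algebra

Put $J=\Psi\bar\Psi^{-1}$. Let $\iota$ be the weight-preserving involution of $\mathcal A$ with $\iota(\alpha)=\alpha$ and $\iota(L(z))=L(-z)^{-1}$. It fixes $a_1$, negates $\hat a_2=a_2-a_1^2/2$, and commutes with $T$.

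**Lemma 5.** We have
$$\log J=c\,\sigma+\sum_{k\ge3\text{ odd}}\zeta(k)s_k$$
for a constant $c$ and derivations $s_k$ of weight $k$. Each $s_k$ commutes with $\sigma$ and $\iota$.

*Proof.* We have $\psi(E)=e^{\pi ia_1/2}\,\Xi\,e^{\pi ia_1/2}$, where
$$\Xi(z)=\lim_n n^{-a_1}L(z+n)\cdots L(z-n)\,n^{a_1}.$$
Let $\vartheta=T\circ(-1)^{\mathrm{wt}}$. The product formula gives
$$\iota\,\Xi(z)=\Xi(-z)^{-1},\qquad\vartheta\,\Xi(z)=\Xi(-z).$$
From $\Xi(i\infty)=e^{-\pi ia_1}$ we get $\Xi(-i\infty)=e^{\pi ia_1}$. Hence $1+2\pi i\,\psi(a_1)=e^{2\pi ia_1}$.

It follows that $\chi=\psi\bar\psi^{-1}$ fixes $a_1$. It is then characterised by $\chi(T\Xi)=\Xi$. So $\chi$ commutes with $\iota$ and $\vartheta$. By (C), $J=\kappa\chi\bar\kappa^{-1}$ commutes with $\sigma$ and $\iota$.

The differential equation of $F$ gives $\vartheta F=F^{-1}$. Hence $\vartheta K=K^{-1}$, and $\vartheta$ commutes with $\kappa$ and $\bar\kappa$. So $\vartheta$ commutes with $J$, which gives $J_{-1}=\bar J=J^{-1}$. Thus $\log J$ has only odd weights.

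Finally, the weight-one part of $K$ is a multiple of $a_1$. Modulo degree $\ge 2$ we have $\Xi\equiv L+\gamma\,\sigma(L)$, with $\gamma$ Euler's constant. So $J^{(1)}\in\mathbb C\sigma$. ∎

Put $\beta=-a_1-\alpha/(\pi i)$ and $D_\pm(z)=z\beta+\hat a_2\pm\frac12[\beta,a_1]$. Define a derivation of weight two by
$$\delta(\alpha)=0,\qquad\delta(L)=D_-L-LD_+.$$
The right side has only negative powers of $z$, as required. Since $\iota D_\pm(z)=-D_\mp(-z)$, applying $\delta$ to $L(-z)^{-1}$ gives
$$\iota\delta\iota=-\delta.\tag{3}$$

Let $\mathfrak u$ be the graded Lie algebra generated by $\sigma,\delta,s_3,s_5,\dots$. Let $U\subset\mathcal G$ be the exponential of its completion. Both $\Psi$ and $\mathfrak u$ preserve $I$. Let $\mathfrak u^\sharp$ and $U^\sharp$ be the images acting on $\mathcal A/I$.

Set $\Phi(\omega)=\Psi_\omega\Theta(\omega)$.

**Lemma 6.** Modulo weights $\ge3$, we have $\log\Phi(1,\tau)\equiv f_1(\tau)\sigma+G\delta$ for some function $f_1$.

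*Proof.* From $\Psi(E)=K^{-1}\Gamma_+(z+1)^{-1}L\,\Gamma_-K$ we get $\Phi(L)=[gL]$, where
$$g=e^{-Gz\alpha/\pi i}\,\Psi(P)\,K^{-1}\,\Gamma_+(z+1)^{-1}.$$
We compute logarithms modulo degree $\ge3$ and modulo multiples of $a_1$.

Modulo weight $\ge3$ we have $\log\Psi(E)\equiv a_1e_1+\hat a_2e_2$. We also have
$$\sum_{m>0}e_2(m\tau)=G-\zeta(2)=-2\pi i\sum_{m>0}m\,e_1(m\tau),\qquad\int_0^{i\infty}t\,e_1(t)\,dt=-\frac{\zeta(2)}{2\pi i}.$$
These give
$$\begin{aligned}\log\Psi(P)&\equiv(G-\zeta(2))\big(\hat a_2-za_1+[\alpha,a_1]/2\pi i\big),\\ \log K^{-1}&\equiv\zeta(2)[\alpha,a_1]/2\pi i,\\ \log\Gamma_+(z+1)^{-1}&\equiv\zeta(2)(\hat a_2-za_1).\end{aligned}$$
Hence $\log g\equiv f_1a_1+GD_-$ modulo degree $\ge3$. To the same order,
$$gL\equiv\big(e^{f_1\sigma}(L)+G\,\delta(L)\big)\,e^{f_1a_1}(1+GD_+),$$
which proves the lemma. ∎

Define $V(\omega_1,\omega_2)=\bar\Psi_{\omega_1}W(\omega_1,\omega_2)\Psi_{\omega_2}^{-1}$. It is holomorphic and homogeneous on the connected domain where $\omega_2/\omega_1$ has positive real or imaginary part. For positively oriented bases,
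$$\Phi(\omega_1)=J_{\omega_1}V(\omega_1,\omega_2)\Phi(\omega_2).\tag{4}$$
The next two identities hold for such bases, and by continuation also for $\omega_1,\omega_2>0$:
$$V(\omega_1,\omega_2)=V(\omega_1,\omega_1+\omega_2)\,J_{\omega_1+\omega_2}\,V(\omega_1+\omega_2,\omega_2),\tag{5}$$
$$\log V(\omega_1,\omega_2)\equiv(\ast)\,\sigma+\frac{\pi i}{\omega_1\omega_2}\,\delta\quad\text{modulo weights}\ge3.\tag{6}$$
Here (5) follows from (4), and (6) follows from Lemma 6 and (2). Propositions 3 and 4, with $\bar\sigma=-\sigma$, give
$$V(N,1)\approx N^\sigma,\qquad V(1,N)\approx N^\sigma.\tag{7}$$

**Lemma 7.** Let $v$ be continuous on $\mathbb R_{>0}^2$ and homogeneous of degree $-k$, with $k\ge3$. Suppose that
$$v(x,y)=v(x,x+y)+v(x+y,y),$$
and that $v(N,1)$ and $v(1,N)$ tend to 0 as $N\to\infty$. Then $v=0$.

*Proof.* Iterating $n$ times gives $v(x,y)=\sum v(\lambda,\mu)$, summed over adjacent pairs at level $n$ of the Stern–Brocot subdivision. Each primitive combination $ix+jy$ occurs in at most two pairs. In each pair, $\max(\lambda,\mu)\ge n\min(x,y)$.

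Moreover $|v(\lambda,\mu)|\le\min(\lambda,\mu)^{-k}\,\epsilon(\max/\min)$, where $\epsilon$ is bounded and tends to 0 at infinity. Since $\sum_{i,j}(ix+jy)^{-k}<\infty$, dominated convergence gives $v(x,y)=0$. ∎

**Proposition 8.** $V$ takes values in $U$.

*Proof.* We show by induction that the weight-$k$ component of $\log V$ lies in $\mathfrak u_k$. For $k\le2$ this is (6).

For $k\ge3$, apply to this component a finite linear combination of coefficients that vanishes on $\mathfrak u_k$. By (5), the induction hypothesis and the Baker–Campbell–Hausdorff formula, the resulting function satisfies the equation of Lemma 7. By (7) it has the required limits. So it vanishes on $\mathbb R_{>0}^2$, and hence everywhere. Such functionals cut out the finite-dimensional space $\mathfrak u_k$. ∎

## 5. Proof of Theorem B

For each $k$, choose finitely many coefficients that restrict to a basis of $\mathfrak u_k^*$. Let $\mathfrak c_k$ be their common kernel among the weight-$k$ derivations.

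By induction on weight, each $g\in\mathcal G$ factors uniquely as $u\,m$, with $u\in U$ and $\log m\in\prod\mathfrak c_k$. The weight-$k$ coefficients of $u$ and $m$ are weighted homogeneous polynomials of weight $k$ in those of $g$.

Factor $\Phi(\omega)=u(\omega)\,m$. By (4) and Proposition 8, $m$ is unchanged under $(\omega_1,\omega_2)\mapsto(\omega_2,-\omega_1)$. It is also unchanged under $\omega_2\mapsto\omega_2+\omega_1$. So $m$ depends only on $\Lambda$, and $u$ satisfies (4).

The weight-$k$ coefficients of $m$ are homogeneous of degree $-k$. At $(1,\tau)$ they are power series in $q$, holomorphic for $|q|<1$. Hence they are modular forms of weight $k$.

Let $\mathcal R=\mathcal M\otimes\mathcal O(U)$, graded by weight. View its elements as functions $\varphi(\Lambda,u)$, and put
$$\operatorname{ev}(\varphi)(\tau)=\varphi(\mathbb Z+\mathbb Z\tau,\,u(1)).$$
Lemma 1, the inclusion $\mathcal M_n\subset\mathcal F_n^\sharp$ and the identity $\Psi\Theta=um$ give $\operatorname{ev}(\mathcal R_{\le n})=\mathcal F_n$.

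In the same way, $\Psi^\sharp\Theta^\sharp=u^\sharp m^\sharp$ gives $\operatorname{ev}(\mathcal R^\sharp_{\le n})=\mathcal F_n^\sharp$ for the subalgebra $\mathcal R^\sharp=\mathcal M\otimes\mathcal O(U^\sharp)$.

It remains to show that $\mathfrak a=\ker\operatorname{ev}$ is zero. Let $\mathfrak u$ act on $\mathcal R$ by differentiating left translations. We show that $\mathfrak a$ is graded and $\mathfrak u$-stable. Fix $\Lambda=\mathbb Z+\mathbb Z\tau$ and omit it from the notation.

*The grading and $\sigma$.* Let $\varphi=\sum_{j\le n}\varphi_j\in\mathfrak a$. By homogeneity,
$$\sum_j\omega^{j-n}\varphi_j(u(\omega))=0$$
for every primitive $\omega\in\Lambda$. Take $\omega_r=r-\tau$, with integers $r\to\infty$. By (4) and (7), $u(\omega_r)\approx\omega_r^\sigma u(1)$. Hence $\varphi_n(\omega_r^\sigma u(1))\to0$.

This expression is a polynomial in $\log\omega_r$, so $\varphi_n(e^{t\sigma}u(1))=0$ for all $t$ and $\tau$. Thus $\mathfrak a$ is graded and $\sigma$-stable.

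*The $s_k$.* Similarly $u(\tau+r)\approx(\tau+r)^{-\sigma}J^{-1}u(1)$. So $\mathfrak a$ is stable under translation by $J^{-1}$, and therefore under $\log J$. Being graded, it is stable under each $s_k$.

*The element $\delta$.* Since $V$ is holomorphic at $(1,1)$, homogeneity and (6) give
$$u(\omega_r)=e^{t_r\sigma}\exp\Big(\frac{\pi i\,\delta}{\omega_r\omega_{r+1}}+O(r^{-3})\Big)u(\omega_{r+1})$$
for some scalars $t_r$. A homogeneous $\varphi\in\mathfrak a$ vanishes at $e^{-t_r\sigma}u(\omega_r)$ and at $u(\omega_{r+1})$. Therefore $(\delta\varphi)(u(\omega_{r+1}))\ll r^{-1}\log^pr$. As before, this gives $\delta\varphi\in\mathfrak a$.

A nonzero homogeneous element of $\mathfrak a$ of least weight would be killed by $\mathfrak u$. It would then lie in $\mathcal M$, on which ev is injective. So $\mathfrak a=0$, and both isomorphisms follow.

Finally, $\operatorname{gr}\mathcal Z\otimes\mathbb C\cong\mathcal R$ is a polynomial ring. Its generators can be chosen to include $E_4$, $E_6$ and the $\delta$-coordinate, whose value is $G$.

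A connected graded ℚ-algebra that becomes polynomial over ℂ is freely generated by homogeneous lifts of any homogeneous basis of its indecomposables. Choose such a basis containing $[2],[4],[6]$, and lift it to $\mathcal Z$. The same argument applies to $\mathcal Z^\sharp$. ∎

By the Poincaré–Birkhoff–Witt theorem, $h/\mathsf M$ and $h^\sharp/\mathsf M$ are the Hilbert series of the enveloping algebras $\mathcal U(\mathfrak u)$ and $\mathcal U(\mathfrak u^\sharp)$.

## 6. Relations from cusp forms

Write $\mathcal U(\mathfrak u)=\mathcal T/\mathcal J$, where $\mathcal T$ is the free algebra on $\sigma,\delta,s_3,s_5,\dots$. Let $\mathcal N$ be the span of the words that contain $\sigma$ or at least three letters $s$. From now on, $a,b\ge3$ are odd.

For $\lambda=m_\lambda\tau+n_\lambda$, put $\langle\lambda,\mu\rangle=n_\lambda m_\mu-m_\lambda n_\mu$. Summing over nonzero $\lambda,\mu\in\mathbb Z+\mathbb Z\tau$, define the absolutely convergent series
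$$F^{j,l}_{ab}(\tau)=\sum\operatorname{sgn}\langle\lambda,\mu\rangle\Big(\frac{m_\lambda}\lambda\Big)^j\Big(\frac{m_\mu}\mu\Big)^l\lambda^{-a}\mu^{-b}.$$
Put
$$\rho(\tau)=\sum_{a,b,j,l}\frac{(\pi i)^{j+l}}{j!\,l!}\,F_{ab}^{j,l}(\tau)\,(\operatorname{ad}\delta)^j(s_a)\,(\operatorname{ad}\delta)^l(s_b).$$
Let $\rho^+$ and $\rho^-$ be the parts with $j+l$ even and odd.

**Proposition 9.** Every weight component of $\rho^\pm(\tau)$ lies in $\mathcal J+\mathcal N$.

*Proof.* Work in the group of $\mathfrak u/(\sigma)$. For $\lambda=n\omega_1+m\omega_2$, put $x_\lambda=-\pi im/(\omega_1\lambda)$. Then $x_\lambda-x_\mu=\pi i\langle\lambda,\mu\rangle/(\lambda\mu)$, where the pairing is normalised by $\langle\omega_1,\omega_2\rangle=1$. We claim that
$$V(\omega_1,\omega_2)=e^{x_{\omega_1}\delta}\Big(\prod_\lambda e^{-x_\lambda\delta}J_\lambda e^{x_\lambda\delta}\Big)e^{-x_{\omega_2}\delta}.\tag{8}$$
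The product is over coprime $m,n>0$, in order of increasing $m/n$.

It converges absolutely and locally uniformly, because $x_\lambda$ is bounded and $J_\lambda=1+O(|\lambda|^{-3})$. The right side of (8) depends only on the differences $x_\lambda-x_\mu$, so it satisfies (5). It also satisfies (6), is homogeneous, and tends to 1 at $(N,1)$ and $(1,N)$. Lemma 7, applied to the first weight in which the logarithms of the two sides could differ, proves (8).

Apply (4) four times, around the cycle $1,\tau,-1,-\tau,1$. By (8), $\prod_\lambda\exp Y_\lambda=1$, where $\lambda$ runs over all primitive vectors in order of argument, and
$$Y_\lambda=\sum_a\zeta(a)\lambda^{-a}\exp\Big(\frac{\pi i\,m_\lambda}{\lambda}\operatorname{ad}\delta\Big)s_a.$$
Since $Y_{-\lambda}=-Y_\lambda$, the linear terms cancel. Modulo words with at least three letters $s$, the product is
$$1+\tfrac14\sum_{\lambda,\mu\text{ primitive}}\operatorname{sgn}\langle\lambda,\mu\rangle\,Y_\lambda Y_\mu=1+\tfrac14\rho.$$
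So the components of $\rho$ lie in $\mathcal J+\mathcal N$.

By Lemma 5 and (3), the substitution $\delta\mapsto-\delta$ preserves $\mathcal J$. It also preserves $\mathcal N$, and it separates $\rho^+$ from $\rho^-$. ∎

For a cusp form $f\in S_k$, let $r_f(X)=\int_0^{i\infty}f(t)(t-X)^{k-2}dt$, with even and odd parts $r_f^\pm$. We use these classical facts [KZ, LZ].

- The polynomials $r_f^\pm$ and $X^{k-2}-1$ satisfy
$$P(X)=P(X+1)+(X+1)^{k-2}P\Big(\frac X{X+1}\Big).\tag{9}$$
The even ones also satisfy $P(X)=-X^{k-2}P(1/X)$.
- The maps $f\mapsto r_f^-$ and $f\mapsto r_f^+\bmod\mathbb C(X^{k-2}-1)$ are injective.
- For $2\le l\le k-2$, Cohen's kernel $\mathcal C=\sum_{\langle\lambda,\mu\rangle=1}\lambda^{l-k}\mu^{-l}$ is a cusp form. The Petersson product $(f,\mathcal C)$ is the coefficient of $X^{l-1}$ in $r_f$, times a nonzero constant depending only on $k$.

For even $n$ and $j=0,1,2$, let $\mathcal L_n^j$ be the span of the vectors $\sum_{a+b=n}F_{ab}^{j,0}(\tau)s_as_b$, as $\tau$ varies. To a polynomial $\sum c_lX^l$ attach the vector $\sum_{a+b=n}c_{b-1}s_as_b$.

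**Lemma 10.** $\mathcal L_n^2$ consists of the vectors attached to the polynomials
$$r_{f_0}^++(r_{f_1}^-)'+(r_{f_2}^+)'',\qquad f_j\in S_{n+2j}.$$
The space $\mathcal L_n^1$ is given by $f_2=0$, and $\mathcal L_n^0$ by $f_1=f_2=0$.

*Proof.* The series
$$C^j_{ab}=\sum\operatorname{sgn}\langle\lambda,\mu\rangle\,\langle\lambda,\mu\rangle^j\lambda^{-a-j}\mu^{-b-j}$$
is a cusp form of weight $k=n+2j$ (compare [DO]). Grouping terms by determinant gives
$$C_{ab}^j=2\sum_{d\ge1}d^{j+1-k}T_d\,\mathcal C,$$
where $T_d$ is the Hecke operator and $\mathcal C$ is Cohen's kernel with $l=b+j$.

On a normalised eigenform $f$, the operator $\sum d^{j+1-k}T_d$ has eigenvalue $L(f,k-1-j)$. This is nonzero by the Euler product, since $k\ge12$. Also $r_f^+$ is purely imaginary and $r_f^-$ is real. So the values of $(C_{ab}^j)_b$ span the space of vectors $(\text{coefficient of }X^{b+j-1}\text{ in }r_f)_b$, for $f\in S_k$.

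Use $m_\mu/\mu-m_\lambda/\lambda=\langle\lambda,\mu\rangle/(\lambda\mu)$ and differentiate termwise in $\tau$. Omitting the subscripts $ab$, we get $F^{0,0}=C^0$ and
$$nF^{1,0}=-(C^0)'-b\,C^1,$$
$$n(n+1)F^{2,0}=(C^0)''+\frac{2(n+1)}{n+2}\,b\,(C^1)'+\frac n{n+2}\,b(b+1)\,C^2.$$
The sums $S_n'+S_{n+2}$ and $S_n''+S_{n+2}'+S_{n+4}$ are direct, so the terms on the right contribute independently to the span. The factors $b$ and $b(b+1)$ correspond to differentiation in $X$. ∎

Put $d_n=\dim S_n$. The *leading word* of a nonzero vector $\sum c_{ab}s_as_b$ is the word with least $a$ that occurs in it.

**Lemma 11.** For $n\ge10$ we have $\dim\mathcal L_n^j=d_n+\dots+d_{n+2j}$. Every leading word $s_as_b$ of $\mathcal L_n^2$ has $b\ge7$.

*Proof.* Put $w=n-2\ge8$. Let $P_0+P_1'+P_2''$ be a polynomial as in Lemma 10, and suppose its coefficients at $X^6,X^8,\dots,X^{w-2}$ vanish. It suffices to show that all $f_j$ are zero.

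Add multiples of $X^{w+4}-1$ to $P_2$ and of $X^w-1$ to $P_0$, so that $P_2(0)=0$ and
$$g:=P_0+P_1'+P_2''=c_0+c_2X^2+c_4X^4.$$
Put $Y=X/(X+1)$. Differentiate (9) for $P_j$ exactly $j$ times, and add the three equations. This gives
$$\begin{aligned}&(w+2)P_1(Y)+2(w+3)P_2'(Y)+(w+3)(w+4)\frac{P_2(Y)}{1-Y}\\&\qquad=(1-Y)^{w+1}\big(g(X)-g(X+1)\big)-(1-Y)g(Y).\end{aligned}\tag{10}$$
Take even parts in $Y$. The polynomial $B(Y)=(w+3)(w+4)P_2(Y)/(1-Y^2)$ then satisfies
$$B(Y)=-g(Y)+\sum_{m=1,2}c_{2m}(Y^{2m}-1)\sum_l\binom{w+1-2m}{2l}Y^{2l}.$$
We have $B(0)=0$ and $B(Y)=Y^{w+2}B(1/Y)$. The first condition gives $c_0+c_2+c_4=0$. Comparing the coefficients of $Y^2$ and $Y^w$, and those of $Y^4$ and $Y^{w-2}$, gives
$$\binom w2c_2+\binom{w-2}2c_4=0,\qquad\Big(\binom w4-\binom w2\Big)c_2+\binom{w-2}4c_4=0.$$
The determinant is $\binom w2\binom{w-2}2(13-2w)/6\ne0$. So $g=0$ and $P_2=0$. Then (10) gives $P_1=0$, and hence $P_0=0$. ∎

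For $n<10$, the only nonzero space is $\mathcal L_8^2$. Since $r_\Delta^+$ is proportional to $X^2(X^2-1)^3$ modulo $X^{10}-1$, this space is spanned by $5s_3s_5-2s_5s_3$.

**Lemma 12.** If $d_n\ge1$, then $s_3s_{n-3}$ is a leading word of $\mathcal L_n^0$. If $d_n\ge2$, so is $s_5s_{n-5}$.

*Proof.* Up to a nonzero constant, the coefficient of $s_as_{n-a}$ attached to $r_f^+$ is
$$\int_1^\infty f(iy)K_a(y)\,dy,\qquad K_a=y^{a-1}+i^ny^{n-a-1}.$$
Take $f=\Delta E_4^lE_6^m\in S_n$. Both $f(iy)$ and $K_3$ have constant sign for $y>1$. This proves the first claim.

If $d_n\ge2$, we may take $l\ge3$, so that $f/j\in S_n$ for the modular invariant $j$. The function $1/j(iy)$ is strictly monotone for $y>1$. So is $K_5/K_3$, which is a quotient of two hyperbolic cosines, or of two hyperbolic sines, in $\log y$. By Chebyshev's integral inequality for the measure $|fK_3|\,dy$, the determinant of the four integrals for $f,f/j$ and $a=3,5$ is nonzero. ∎

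## 7. Proof of Theorem A

### Upper bounds

Order the words of each weight as follows. A word is larger if it has fewer letters $\sigma$. Ties are broken by fewer letters $s$, then by fewer letters $\delta$, and then lexicographically with $\sigma>\delta>s_3>s_5>\cdots$.

This order is compatible with concatenation. So $\mathcal U(\mathfrak u)$ is spanned by the words that contain no largest word of an element of $\mathcal J$. The following are such largest words.

1. $\sigma s_a$ for every $a$, by Lemma 5.
2. The words $s_as_b$ of Lemma 12. They come from the $\delta$-free part of $\rho^+$.
3. $\delta s_as_b$, where $s_as_b$ is a leading word of $\mathcal L_n^1$ that is not of type 2. They come from $\rho^-$, in which $\delta s_as_b$ has coefficient $\pi iF^{1,0}_{ab}$.
4. $\sigma\delta\delta s_as_b$, where $s_as_b$ is a leading word of $\mathcal L_n^2$ but not of $\mathcal L_n^1$.

For type 4, take an element of $\mathcal J$ congruent modulo $\mathcal N$ to a linear combination of weight-$(n+4)$ components of $\rho^+$. Form its commutator with $\sigma$. The commutator of $\sigma$ with the $\delta$-free part of $\rho^+$ lies in $\mathcal J$ by Lemma 5, so we may subtract it. The largest possible words that remain are $\sigma\delta\delta s_as_b$, and their coefficients come from $\frac12(\pi i)^2F^{2,0}_{ab}$.

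For $l=1,2$ we have $\sum_n\max(d_n-l,0)x^n=x^{12l}\mathsf S$. By Lemma 11 and the description of $\mathcal L_8^2$, the four types have generating series
$$x\mathsf O,\qquad\mathsf S-x^{24}\mathsf S,\qquad\mathsf S+x^{26}\mathsf S,\qquad x\mathsf S.$$

None of these words contains another. Two of them can overlap only in a single letter $s_3$ or $s_5$ that ends the first and begins a word of type 2. By Lemma 11, the first word must then be $\sigma s_3$, $\sigma s_5$ or $\sigma\delta\delta s_3s_5$. Words of type 2 end in $s_b$ with $b\ge7$, so there are no longer chains. The overlaps therefore have generating series
$$x(\mathsf S-x^{24}\mathsf S)+x^8(x^{12}-x^{24})\mathsf S.$$

By the inclusion–exclusion (cluster) formula [GJ], the words avoiding all four types are counted by
$$\frac1{1-(\text{letters})+(\text{forbidden words})-(\text{overlaps})}.$$
The denominator is
$$1-x-x^2-(1-x)\mathsf O+2\mathsf S-(x^{20}+x^{24}-x^{25}-x^{26}-x^{32})\mathsf S.$$
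A direct expansion gives $1-x-x^2-(1-x)\mathsf O+2\mathsf S=\mathsf MQ$. This proves the upper bound for $h$.

For $\mathfrak u^\sharp$, omit the letter $\sigma$. Only types 2 and 3 remain, and they have no overlaps. The denominator is
$$1-x^2-\mathsf O+2\mathsf S-(x^{24}-x^{26})\mathsf S=\mathsf M\,(Q^\sharp-x^{36}+x^{38}).$$
This proves the upper bound for $h^\sharp$.

### Lower bounds

Set $\alpha=0$. Then $\sigma=\operatorname{ad}a_1$ and
$$\delta(a_k)=[\hat a_2,a_k]-[a_1,a_{k+1}].$$
So $(\operatorname{ad}\delta)^j\sigma=\operatorname{ad}(\delta^ja_1)$. Modulo words with at least two letters $a_1$, we have $\delta^ja_1\equiv(2\operatorname{ad}a_2)^ja_1$.

These elements generate a free algebra, so the derivations $(\operatorname{ad}\delta)^j\sigma$ generate a free Lie algebra. Together with $\delta$ they generate a subalgebra of $\mathfrak u$ whose enveloping algebra has Hilbert series
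$$\frac1{1-x^2}\cdot\frac1{1-x/(1-x^2)}=\frac1{1-x-x^2}.$$

Modulo $I$ we have $\delta=\operatorname{ad}a_2$, $[s_k,\delta]=\operatorname{ad}(s_ka_2)$ and $J=\chi$. Modulo words of length $\ge3$,
$$(\log J)(a_2)\equiv\psi(a_2)-T\psi(a_2).$$
For odd $k\ge3$, the coefficient of $a_ka_2$ in $\psi(a_2)$ is the coefficient of $z^{-2}$ in $\sum_{n>m}(z+n)^{-k}(z+m)^{-2}$. It equals $\zeta(k)+(k-1)\zeta(k)=k\zeta(k)$. The coefficient of $a_2a_k$ is likewise $-k\zeta(k)$.

Thus $s_ka_2$ is $2k\,a_ka_2$ plus words that are longer, or of length two with a smaller first index. None of the words $a_2,\,a_3a_2,\,a_5a_2,\dots$ is a prefix of another. Hence $a_2$ and the $s_ka_2$ generate a free algebra.

So $\mathfrak u^\sharp$ contains a free Lie algebra on generators of weights $2,5,7,9,\dots$. Its enveloping algebra has Hilbert series $1/(1-x^2-x^2\mathsf O)$. This completes the proof of Theorem A. ∎

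## References

- [Ba] H. Bachmann, *The algebra of bi-brackets and regularized multiple Eisenstein series*, J. Number Theory 200 (2019).
- [BI] H. Bachmann, J.-W. van Ittersum, *Formal multiple Eisenstein series and their derivations*, with an appendix by N. Matthes.
- [BKa] H. Bachmann, H. Kanno, *The $\mathfrak{sl}_2$-algebra structure of multiple Eisenstein series*, arXiv:2609.03777.
- [BK1] H. Bachmann, U. Kühn, *The algebra of generating functions for multiple divisor sums and applications to multiple zeta values*, arXiv:1309.3920.
- [BK2] H. Bachmann, U. Kühn, *A dimension conjecture for q-analogues of multiple zeta values*, arXiv:1708.07464.
- [DO] N. Diamantis, C. O'Sullivan, *Kernels for products of L-functions*, Algebra Number Theory 7 (2013).
- [GJ] I. Goulden, D. Jackson, *An inversion theorem for cluster decompositions of sequences with distinguished subsequences*, J. London Math. Soc. 20 (1979).
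- [HMW] M. Hirose, T. Maesaka, T. Watanabe, *A unified proof of conjectures on the spaces of multiple q-zeta values*, arXiv:2605.28584.
- [Ki] K. Kina, *On the space defined by the modular transformation law for multiple Eisenstein series*, arXiv:2611.02331.
- [KZ] W. Kohnen, D. Zagier, *Modular forms with rational periods*, in: Modular Forms (R. Rankin, ed.), 1984, 197–249.
- [LZ] J. Lewis, D. Zagier, *Period functions for Maass wave forms. I*, Ann. of Math. 153 (2001).
- [Ok] A. Okounkov, *Hilbert schemes and multiple q-zeta values*, Funct. Anal. Appl. 48 (2014).
- [Ru] S. Ruijsenaars, *First order analytic difference equations and integrable quantum systems*, J. Math. Phys. 38 (1997).
- [Ta] Y. Takeyama, *A new deformation of multiple zeta value*, arXiv:2406.19641.
- [Yu] Yu, *Modularity criteria for multiple Eisenstein series*, preprint (2026), as quoted in [Ki].
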